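\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rec}{rec}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tphi}{\widetilde{\phi}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title[]{Elliptic Curves over Totally Real Cubic Fields\\ are Modular over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weil restriction to $\Q$ of any elliptic curve over a totally real cubic field is modular: its $L$-function is that of an automorphic representation of $\GL_6$ over $\Q$. This strengthens, and uses, a theorem of Derickx, Najman and Siksek. The new ingredient is base change and automorphic induction for $\GL_n$, for every $n$, along non-normal cubic extensions of number fields, and more generally along extensions of prime degree with dihedral Galois closure.
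\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, let $F$ be a subfield of $K$, and put $d=[K:F]$. The Weil restriction $A=\Res_{K/F}E$ is an abelian variety of dimension $d$ with the same $L$-function as $E$. We say that $E$ is \textbf{modular over $F$} if there is an automorphic representation $\Pi$ of $\GL_{2d}(\A_F)$ such that $L_v(A,s)=L(s-\frac12,\Pi_v)$ at every finite place $v$ of $F$. (Throughout, cuspidal representations are unitary, and an automorphic representation of $\GL_n$ means an isobaric sum of cuspidal ones.) Langlands' reciprocity conjecture predicts that $E$ is modular over every subfield of $K$.

The case $F=K$ is modularity in the usual sense. It was proved for $K=\Q$ in \cite{Wiles,TW,BCDT}, for real quadratic $K$ by Freitas, Le Hung and Siksek \cite{FLS}, and then in degree $3$ in \cite{DNS}.

\begin{thm}[Derickx, Najman and Siksek]\label{thm:DNS}
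Every elliptic curve over a totally real cubic field $K$ is modular over $K$.
\end{thm}

Box \cite{Box} has since treated totally real quartic fields not containing $\sqrt5$. Imaginary quadratic fields are treated in \cite{OpenAI}, following work of Caraiani and Newton \cite{CN}. All these results have $F=K$. To pass to a smaller field one needs automorphic induction, which Arthur and Clozel \cite{AC} supply for cyclic extensions. Almost all cubic fields are non-normal, and for these the available result \cite{JPSS1,JPSS2} induces only characters. (See \cite{MR} for another approach, and \cite{Wang} for a recent low rank analogue for $A_4$-quartic extensions.)

\begin{thm}[Jacquet, Piatetski-Shapiro and Shalika]\label{thm:JPSS}
Along a non-normal cubic extension, automorphic induction exists for $\GL_1$ and base change exists for $\GL_2$.
\end{thm}

Our main result is the full reciprocity conjecture for the curves of Theorem~\ref{thm:DNS}.

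\begin{thm}\label{thm:main}
Every elliptic curve $E$ over a totally real cubic field $K$ is modular over every subfield of $K$. In particular $L(E/K,s)=L(s-\frac12,\Pi)$ for an automorphic representation $\Pi$ of $\GL_6(\A_\Q)$. If $E$ is not a $\Q$-curve, then $\Pi$ is cuspidal and is the weak lift of a globally generic cuspidal representation of the split group $\SO_7$ over $\Q$.
\end{thm}

The representation of $\SO_7$ is the one whose existence is predicted by Gross \cite{Gross}. We obtain Theorem~\ref{thm:main} by removing the restrictions on the rank from Theorem~\ref{thm:JPSS}.

\begin{thm}\label{thm:dihedral}
Let $K/F$ be an extension of number fields of odd prime degree $\ell$ whose Galois closure has dihedral Galois group $D$ of order $2\ell$. For every $n$:
\begin{enumerate}
\item[(a)] every automorphic representation of $\GL_n(\A_F)$ has a base change to $\GL_n(\A_K)$;
\item[(b)] every automorphic representation of $\GL_n(\A_K)$ has an automorphic induction to $\GL_{n\ell}(\A_F)$.
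\end{enumerate}
Both agree with the local Langlands correspondence at every place of $F$ whose decomposition group is a proper subgroup of $D$.
\end{thm}

The finitely many excluded places are totally ramified in $K$. They cause no difficulty for $L$-functions, and we deduce the following.

\begin{thm}\label{thm:tower}
Let $K/F$ be a tower of extensions of number fields, each of prime degree with cyclic or dihedral Galois closure; for example, any cubic extension. An elliptic curve over $K$ that is modular over $K$ is modular over $F$.
\end{thm}

One would like Theorem~\ref{thm:main} for all totally real fields. We do not prove this: our method does not reach quartic fields with Galois group $A_4$ or $S_4$. Nor do we prove that elliptic curves over complex cubic fields are modular.

We briefly explain the method. Let $M$ be the Galois closure of $K/F$ and $k/F$ its quadratic subextension. Cyclic base change from $F$ up to $M$, followed by descent to $K$, gives a candidate for (a). At the places inert in $k$, however, its Satake parameters are known only up to sign. By work of Jacquet and of Feigon, Lapid and Offen, these signs can be read off from unitary periods. We recover them by comparing a relative trace formula for two Hermitian forms over $k$ with one for two forms over $M$ that are Hermitian for two \emph{different} reflections in $D$. The idea of detecting Galois invariance through generators of the Galois group appears in work of Getz \cite{Getz}, and a related twisted relative trace formula, for biquadratic extensions, is studied by Getz and Wambach \cite{GW}.

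\section{Cyclic base change and unitary periods}

Write $\rec$ for the local Langlands correspondence. Let $F'/F$ be a finite extension, and let $\tau$, $\pi$ be automorphic representations over $F$, $F'$ respectively. We say that $\pi$ is a \emph{base change} of $\tau$ at $v$ if $\rec(\pi_w)$ is the restriction of $\rec(\tau_v)$ for all $w\mid v$. We say that $\tau$ is an \emph{induction} of $\pi$ at $v$ if $\rec(\tau_v)=\bigoplus_{w\mid v}\Ind\rec(\pi_w)$. When these hold at almost all $v$ we write $\pi=\tau_{F'}$ and $\tau=\AI_{F'/F}(\pi)$ respectively. Such lifts are unique by strong multiplicity one \cite{JS}.

Local components of automorphic representations are unitary and generic. The parameters of unitary generic representations are the sums of tempered parameters and of pairs $\rho|\cdot|^a\oplus\rho|\cdot|^{-a}$ with $\rho$ tempered and $0<a<\frac12$. This class is stable under restriction and induction.

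For the next theorem see \cite[Chapter 3]{AC}, \cite{Henniart} and \cite[Lemma VII.2.6]{HT}.

\begin{thm}[Arthur and Clozel]\label{thm:AC}
Let $F'/F$ be cyclic of prime degree. Base change and induction exist, and are valid at every place. Let $\tau$, $\pi$ be cuspidal over $F$, $F'$.
\begin{itemize}
\item $\tau_{F'}$ is cuspidal unless $\tau$ is isomorphic to its twist by a non-trivial character of $\Gal(F'/F)$. In that case $\tau$ is induced from a cuspidal representation, and $\tau_{F'}$ is the sum of the Galois conjugates of the latter.
\item $\AI_{F'/F}(\pi)$ is cuspidal if and only if $\pi$ is not Galois invariant. If $\pi$ is Galois invariant, it is the base change of exactly $[F':F]$ representations, which are twists of one another by the characters of $\Gal(F'/F)$.
\end{itemize}
\end{thm}

Now let $k/F$ be a quadratic extension, with non-trivial automorphism $t$ and quadratic character $\eta$. Put $\A=\A_F$, $G=\Res_{k/F}\GL_n$ and $g^*=t(g)^{\mathrm T}$. The group $G$ acts on $X=\{x\in G: x^*=x\}$ by $x\cdot g=g^*xg$, and on functions by $(R(g)\phi)(x)=\phi(x\cdot g)$. Write $\one$ for the characteristic function of $X(\cO_v)$, and $\phi^\eta=(\eta_v\circ\det)\phi$ for a function $\phi$ on $X(F_v)$. For $\phi\in C_c^\infty(X(\A))$ let
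\[
\theta_\phi(g)=\sum_{x\in X(F)}\phi(x\cdot g).
\]
This is a function of uniform moderate growth on $G(F)\backslash G(\A)$, and $\log|\det g|$ is bounded on its support. If $\Pi$ is a cuspidal representation of $G(\A)$ on which the central subgroup $\R_{>0}$ acts trivially, define $\theta_\phi^\Pi\in\Pi$ by
\[
\langle\theta^\Pi_\phi,\varphi\rangle=\int_{G(F)\backslash G(\A)}\theta_\phi\,\overline{\varphi}\qquad(\varphi\in\Pi).
\]

\begin{thm}[Jacquet; Feigon, Lapid and Offen]\label{thm:FLO}
Fix a non-trivial character $\psi$ of $F\backslash\A$. Let $\tau$ be a cuspidal representation of $\GL_n(\A)$, trivial on $\R_{>0}$, such that $\Pi=\tau_k$ is cuspidal. There are non-zero $G(F_v)$-equivariant maps
\[
\alpha(\tau_v):C_c^\infty(X(F_v))\longrightarrow\Pi_v,
\]
depending up to a scalar only on $k_v/F_v$, $\psi_v$ and $\tau_v$, with the following properties.
\begin{enumerate}
\item[(i)] Suitably scaled, they send $\one$ to the spherical vector for almost all $v$, and for $\phi=\bigotimes\phi_v$ we have
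$\theta^\Pi_\phi=\bigotimes_v\alpha(\tau_v)\phi_v+\bigotimes_v\alpha(\tau_v)\phi_v^\eta$.
\item[(ii)] $\alpha(\tau_v\otimes\eta_v)$ is proportional to $\phi\mapsto\alpha(\tau_v)\phi^\eta$.
\item[(iii)] If two such local representations $\tau_v$, $\tau_v'$ have the same base change to $k_v$, and $\alpha(\tau_v)$, $\alpha(\tau'_v)$ are proportional, then $\tau_v\cong\tau'_v$.
\end{enumerate}
\end{thm}

This is a restatement of \cite[Section 3 and Theorems 10.2, 12.4]{FLO}, which build on \cite{Jacquet2}. There the period over the unitary group of $x\in X(F)$ is factored into local functionals $\alpha_x^{\tau_v}$, and our map is given by $\langle\alpha(\tau_v)\phi,W\rangle=\int\phi(x)\overline{\alpha_x^{\tau_v}(W)}\,dx$. Unfolding gives (i), since the $G(F)$-orbits on $X(F)$ correspond bijectively to the $G(\A)$-orbits on $X(\A)$ with $\eta(\det x)=1$. The local functionals are characterized by an identity between the relative Bessel distribution at $\phi$ and the Bessel distribution of $\tau_v$ at a matching function on $\GL_n(F_v)$. Matching commutes up to sign with multiplication by $\eta_v\circ\det$, which gives (ii). Every function on $\GL_n(F_v)$ has a match \cite{Jacquet1,AG}, and Bessel distributions of inequivalent representations are linearly independent, which gives (iii).

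If $v$ splits in $k$, then $X(F_v)\cong\GL_n(F_v)$ and $\alpha(\tau_v)\phi$ is a multiple of the operator $\tau_v^\vee(\phi)$. Moreover, an irreducible representation of $G(F_v)=\GL_n(F_v)^2$ receives a non-zero equivariant map from $C_c^\infty(X(F_v))$ only if its two factors are isomorphic. Unramified representations at inert places are $t$-invariant. So, by strong multiplicity one, only $t$-invariant cuspidal representations occur in $\theta_\phi$.

\section{An overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

Let $K/F$ be as in Theorem~\ref{thm:dihedral}, with Galois closure $M$ and quadratic subextension $k/F$ of $M/F$. Let $\sigma$ generate $\Gal(M/k)$, and let $\omega$ be a Hecke character of $k$ cutting out $M$, so that $\omega^t=\omega^{-1}$. The character of $M/K$ is $\eta_K=\eta\circ N_{K/F}$. Write $D_v$ for a decomposition group at $v$, and call $v$ \emph{exceptional} if $D_v=D$.

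Sections~\ref{sec:converse}--\ref{sec:bc} prove the following two theorems. The first is a variant of the converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS}, valid over any number field $F$.

\begin{thm}\label{thm:converse}
Let $m\ge2$, and let $\Pi=\bigotimes\Pi_v$ be an irreducible admissible representation of $\GL_m(\A_F)$ with unitary generic components and central character trivial on $F^\times$. Let $S\ne\emptyset$ be a finite set of finite places, and fix a supercuspidal representation $\rho_v$ of $\GL_{m-1}(F_v)$ for each $v\in S$. Consider the cuspidal representations $\tau$ of $\GL_{m-1}(\A_F)$ such that $\tau_v$ is an unramified twist of $\rho_v$ for all $v\in S$. Suppose that, for each such $\tau$, the complete $L$-functions $L(s,\Pi\times\tau)$ and $L(s,\Pi^\vee\times\tau^\vee)$ are entire, bounded in vertical strips, and satisfy
\[
L(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)L(1-s,\Pi^\vee\times\tau^\vee).
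\]
Then some irreducible subquotient $\Pi'$ of the space of automorphic forms satisfies $\Pi'_v\cong\Pi_v$ for all $v\notin S$.
\end{thm}

\begin{thm}\label{thm:bc}
Suppose there are no exceptional places. Let $\tau$ be a cuspidal representation of $\GL_n(\A_F)$ that is supercuspidal at two finite places $v_0\ne v_1$ which split completely in $M$. Then $\tau$ has a cuspidal base change to $K$, valid at every place.
\end{thm}

In this section we assume these and deduce Theorems~\ref{thm:main}, \ref{thm:dihedral} and~\ref{thm:tower}.

Call a cuspidal $\tau$ over $F$ \emph{primitive} if $\tau_M$ is cuspidal, and a cuspidal $\pi$ over $K$ \emph{primitive} if $\AI_{M/k}(\pi_M)$ is cuspidal. The \emph{candidates} for a primitive $\tau$ are the two descents of $\tau_M$ to $K$. The candidates for a primitive $\pi$ are the two descents of $\AI_{M/k}(\pi_M)$ to $F$. If the required lift exists, it is a candidate. Both candidates are valid at every place that splits in $k$.

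The next lemma is a simple form of a familiar device; compare \cite[Section 3.6]{Ram}.

\begin{lem}\label{lem:aux}
Let $\tau$ be primitive and let $\Sigma$ be a set of places of $F$. Suppose every finite subset of $\Sigma$ splits completely in some cyclic extension $F'/F$ of prime degree, disjoint from $M$, such that $\tau_{F'}$ is primitive and has a base change to $KF'$ valid everywhere. Then one candidate for $\tau$ is valid at all places of $\Sigma$. The same holds for the induction of a primitive $\pi$.
\end{lem}
\begin{proof}
The candidates over $F'$ are the base changes of the candidates over $F$. So on each finite subset of $\Sigma$ one of the latter is valid. As there are only two, one of them is valid on all of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dihedral}]
It suffices to lift cuspidal representations. Recall that the Rankin--Selberg $L$-function of two cuspidal representations of different ranks is entire, is bounded in vertical strips and satisfies its functional equation \cite{CPS2}.

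\emph{Step 1: primitive $\pi$, no exceptional places.}
Define $\Pi_v$ by $\rec(\Pi_v)=\bigoplus_{w\mid v}\Ind\rec(\pi_w)$. The central character of $\Pi=\bigotimes\Pi_v$ is the restriction to $\A_F^\times$ of that of $\pi$, times a power of $\eta$. We apply Theorem~\ref{thm:converse} with $m=n\ell$, taking for $S$ two finite places that split completely in $M$. Each relevant $\tau$ has a base change $\tau_K$ by Theorem~\ref{thm:bc}. By inductivity, $\Pi\times\tau$ and $\pi\times\tau_K$ have the same global $L$- and $\varepsilon$-factors. Since $n\neq n\ell-1$, the hypotheses hold and we obtain $\Pi'$. The base change to $k$ of the cuspidal support of $\Pi'$ is the cuspidal representation $\AI_{M/k}(\pi_M)$, by strong multiplicity one. Hence $\Pi'$ is cuspidal and is a candidate. It is therefore also valid at the places in $S$.

\emph{Step 2: primitive $\tau$, no exceptional places.}
For $n=1$ we compose with the norm. For $n\ge2$ we apply Theorem~\ref{thm:converse} over $K$ to the tensor product of the local base changes of $\tau$. Let $S$ consist of two places of $K$ above one finite place of $F$ that splits completely in $M$. Prescribe there two supercuspidal representations that are not unramified twists of each other. For each relevant $\pi$ on $\GL_{n-1}(\A_K)$, the representation $\pi_M$ is cuspidal and is not $D$-invariant. It is invariant under $\Gal(M/K)$, so it is not $\sigma$-invariant, and $\pi$ is primitive. By Step 1 the $L$-function to be checked is $L(s,\tau\times\AI_{K/F}(\pi))$. Since $n\ne(n-1)\ell$, we conclude as before.

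\emph{Step 3: primitive representations in general.}
Given finitely many non-exceptional places, choose a quadratic extension $F'/F$ in which they split, with $F'_v\cong k_v$ at every exceptional $v$. Require also that $F'$ ramify at one further place, above which $M$ and the given representation are unramified. This last condition makes $F'$ disjoint from $M$, and preserves primitivity by Theorem~\ref{thm:AC}. The extension $MF'/F'$ has no exceptional places, so Lemma~\ref{lem:aux} applies.

\emph{Step 4: the remaining cases.}
Suppose $\pi$ is not primitive. If $\pi=\AI_{M/K}(\pi_1)$, then its induction is $\AI_{k/F}\AI_{M/k}(\pi_1)$. Otherwise $\pi_M$ is cuspidal and $D$-invariant. The involution $t$ permutes its $\ell$ descents to $k$, and so fixes one. Thus $\pi_M=\tau_M$ for a primitive $\tau$, and after twisting $\tau$ by $\eta$ if necessary, $\pi=\tau_K$. By the projection formula the induction of $\pi$ is
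\[
\tau\boxplus\AI_{k/F}(\tau_k\otimes\omega)\boxplus\dots\boxplus\AI_{k/F}(\tau_k\otimes\omega^{(\ell-1)/2}).
\]

Suppose $\tau$ is not primitive. If $\tau=\AI_{k/F}(\tau_1)$, then its base change is $\AI_{M/K}((\tau_1)_M)$. Otherwise $\tau_k$ is cuspidal and induced from $M$. The group $\Gal(M/K)$ fixes one of the $\ell$ cuspidal constituents of $\tau_M$, so $\tau_k=\AI_{M/k}(\pi_M)$ for a primitive $\pi$. After twisting $\pi$ by $\eta_K$ if necessary, $\tau=\AI_{K/F}(\pi)$. By Mackey's formula the base change of $\tau$ is
\[
\pi\boxplus\AI_{M/K}(\pi_M^{\sigma})\boxplus\dots\boxplus\AI_{M/K}\bigl(\pi_M^{\sigma^{(\ell-1)/2}}\bigr).
\]
All these identities hold for the local parameters at every non-exceptional place.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $\pi$ be the representation of $\GL_2(\A_K)$ attached to the curve. Theorems~\ref{thm:dihedral} and~\ref{thm:AC} give $\Pi=\AI_{K/F}(\pi)$, valid outside a finite set $S$ of finite places. Fix $v\in S$. Choose a finite order Hecke character $\chi$ of $F$ that is trivial at $v$, and so ramified at the rest of $S$ that the $L$-factors of $\Pi\otimes\chi$, $\pi\otimes(\chi\circ N_{K/F})$ and their duals are trivial there. Comparing the two functional equations shows that
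\[
\frac{L(1-s,\Pi_v^\vee)}{L(s,\Pi_v)}\qquad\text{and}\qquad\prod_{w\mid v}\frac{L(1-s,\pi_w^\vee)}{L(s,\pi_w)}
\]
have the same zeros and poles. As the representations are unitary and generic, the denominators have their poles in $\Re s<\frac12$ and the numerators have theirs in $\Re s>\frac12$. Hence $L(s,\Pi_v)=\prod_{w\mid v}L(s,\pi_w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:DNS} and~\ref{thm:tower} give $\pi$ and $\Pi=\AI_{K/\Q}(\pi)$. Suppose $E$ is not a $\Q$-curve, so that in particular it has no complex multiplication. Let $M$ be the Galois closure of $K$, possibly $K$ itself, and let $\sigma\in\Gal(M/\Q)$ have order $3$. By Faltings' isogeny theorem $\pi_M$ is cuspidal and not $\sigma$-invariant, so $\Pi$ is cuspidal.

Up to finitely many Euler factors, $L(s,\Pi,\wedge^2)$ is the product of $\zeta_K(s)$ and a second factor. This factor is $L(s,\pi\times\pi^\sigma)$ if $M=K$, and is an Asai $L$-function of $\pi_M^\sigma$ relative to $M/K$ otherwise. Neither vanishes at $s=1$ \cite[Theorem 5.1]{Shahidi}. So the partial exterior square $L$-function has a pole there. By \cite{GRS}, a cuspidal representation of $\GL_6$ with this property is a weak lift of a globally generic cuspidal representation of $\SO_7$.
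\end{proof}

\section{Proof of Theorem~\ref{thm:converse}}\label{sec:converse}

Embed $H=\GL_{m-1}$ in the upper left corner of $\GL_m$. Let $P^+$ and $P^-$ be the subgroups of matrices whose last row, respectively last column, is that of the identity. We use the following facts from \cite[Sections 6 and 7]{CPS}. To a smooth vector $\xi\in\Pi$ with Whittaker function $W_\xi$ one attaches two series $U_\xi$, $V_\xi$ of moderate growth on $\GL_m(\A)$, equivariantly in $\xi$.
\begin{itemize}
\item $U_\xi$ is left invariant under $F^\times P^+(F)$, and $V_\xi$ under $F^\times P^-(F)$. The Whittaker coefficient of $U_\xi$ is $W_\xi$.
\item Both are rapidly decreasing on $H(F)\backslash H(\A)^1$.
\item If $\tau$ is a cuspidal representation of $H(\A)$ whose twisted $L$-functions have the properties stated in the theorem, then Mellin inversion gives
\begin{equation}\label{eqn:orth}
\int_{H(F)\backslash H(\A)^1}(U_\xi-V_\xi)\,\varphi=0\qquad(\varphi\in\tau).
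\end{equation}
\end{itemize}

For $v\in S$ let $H_v^0=\{h\in H(F_v):|\det h|=1\}$. Take a Whittaker function $W_v$ of $\rho_v^\vee$ with $W_v(1)\ne0$. Its product with the characteristic function of $H^0_v$ is compactly supported modulo the maximal unipotent subgroup. By the theory of the Kirillov model \cite{BZ}, restriction to $H(F_v)$ is injective on the Whittaker model of $\Pi_v$, and this product is the restriction of $W_{\xi_v}$ for some $\xi_v\in\Pi_v$. Hence the $H_v^0$-module generated by $\xi_v$ embeds in $\rho_v^\vee$.

Let $\xi=\xi_S\otimes\xi^S$, where $\xi_S=\bigotimes_{v\in S}\xi_v$ and $\xi^S$ is arbitrary. Since $\rho_v^\vee$ has no non-zero proper Jacquet modules, $U_\xi-V_\xi$ is cuspidal on $H(F)\backslash H(\A)^1$. It satisfies \eqref{eqn:orth} for the $\tau$ in the statement. For any other cuspidal $\tau$ there is some $v\in S$ such that $\tau_v$ and $\rho_v$ have no common $H_v^0$-constituent, and then \eqref{eqn:orth} holds trivially. So $U_\xi(1)=V_\xi(1)$. Let $J\subset\prod_{v\in S}\GL_m(\cO_v)$ be a principal congruence subgroup, proper at each $v\in S$, that fixes $\xi_S$. Varying $\xi^S$, we find that $U_\xi=V_\xi$ on $\mathcal{G}=J\times\GL_m(\A^S)$.

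Every element of $\Gamma=\GL_m(F)\cap\mathcal{G}$ can be written as
\[
z\begin{pmatrix}a&b\\ c&1\end{pmatrix}=z\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}a-bc&0\\ c&1\end{pmatrix},
\]
with $z$ a scalar and all three factors in $\Gamma$. Thus $U_\xi|_{\mathcal G}$ is left $\Gamma$-invariant. By weak approximation it extends uniquely to $\GL_m(F)\backslash\GL_m(\A)$, and the extension has moderate growth.

The extension is non-zero if $W_\xi(1)\ne0$. Indeed, $U_\xi$ is then non-zero somewhere on $N(\A)$, where $N\subset P^+$ is the upper unipotent subgroup, and $N(\A)=N(F)(N(\A)\cap\mathcal G)$. We have therefore embedded $\bigotimes_{v\notin S}\Pi_v$ in the space of automorphic forms. Any irreducible subquotient of the representation generated by the image will serve as $\Pi'$. \qed

\section{Pairs of Hermitian forms}\label{sec:pairs}

We keep the notation of Section~\ref{sec:overview}. Let $s_1$ generate $\Gal(M/K)$, and let $s_2$ be the reflection with $s_1s_2=\sigma$. Put $K_i=M^{s_i}$, so that $K_1=K\cong K_2$. Let
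\[
\tG=\Res_{M/F}\GL_n,\qquad X_i=\{y\in\tG: s_i(y)^{\mathrm T}=y\},
\]
with $\tG$ acting on $X_i$ by $y\cdot g=s_i(g)^{\mathrm T}yg$. We compare the $\tG$-orbits on $Y=X_1\times X_2$ with the $G$-orbits on $Z=X\times X$. Tensor products of algebras are over $F$, and $N$ now denotes $N_{M/k}$.

\subsection{Regular orbits}
Let $R$ be $F$ or one of its completions. A point $y\in Y(R)$ gives forms $h_i(u,u')=s_i(u)^{\mathrm T}y_iu'$ on $(R\otimes M)^n$. Define a $\sigma$-semilinear bijection $\Phi$ by $h_2(u,u')=h_1(\Phi u,u')$. Since both forms are Hermitian,
\[
h_1(u,\Phi u')=\sigma\bigl(h_1(\Phi u,u')\bigr).
\]
Thus $\Phi^\ell$ is linear and self-adjoint for both forms, and its characteristic polynomial $P$ has coefficients in $R$. We call $y$ \emph{regular} if $P$ is separable. In that case let $L=R[\gamma]$ be the quotient of the polynomial ring by $P$. With $\gamma$ acting as $\Phi^\ell$, our module is free of rank one over $L\otimes M$. After choosing a generator,
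\[
h_i(u,u')=\Tr_{L\otimes M/R\otimes M}\bigl(b_i\,s_i(u)\,u'\bigr),\qquad b_i\in(L\otimes K_i)^\times,
\]
and $\Phi u=s_1(b_2/b_1)\sigma(u)$. Note that $Nb_i\in L^\times$. It follows that the orbits with polynomial $P$ correspond to the pairs $(b_1,b_2)$ with $Nb_2=\gamma Nb_1$, modulo
\[
(b_1,b_2)\sim\bigl(u\,s_1(u)\,b_1,\ u\,s_2(u)\,b_2\bigr),\qquad u\in(L\otimes M)^\times.
\]
An element $u$ of the stabilizer is fixed by $\sigma$. So the stabilizer is the norm one torus $T$ of $L\otimes k$ over $L$.

The same discussion applies to $Z$, with $(k,t,t,1)$ in place of $(M,s_1,s_2,\ell)$. Here $P$ is the characteristic polynomial of $x_1^{-1}x_2$. The regular orbits with polynomial $P$ correspond to the pairs $(a_1,a_2)\in(L^\times)^2$ with $a_2=\gamma a_1$, modulo simultaneous scaling by norms from $L\otimes k$. The stabilizer is the same torus $T$. We define the \emph{norm} of a regular orbit on $Y(R)$ by $(b_1,b_2)\mapsto(Nb_1,Nb_2)$.

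\begin{lem}\label{lem:orbits}
The norm is injective on regular orbits. A regular orbit on $Z(F)$ is a norm if and only if it is a norm over every completion of $F$.
\end{lem}
\begin{proof}
Fix $P$, and let $B$ be the group over $L$ of pairs $(b_1,b_2)$ with $Nb_1=Nb_2$. We have exact sequences
\[
1\to T\to\Res_{L\otimes M/L}\Gm\to B\to1,\qquad 1\to T\to\Res_{L\otimes k/L}\Gm\to\Gm\to1.
\]
For surjectivity in the first, pass to an algebraic closure. Then $u$ labels the vertices of a $2\ell$-gon, and its image labels each edge by the product of its ends. The only relation among the edge labels is that their alternating product is $1$. In particular there is one geometric orbit with polynomial $P$, and regular orbits are closed.

By Hilbert's Theorem 90, the orbits with polynomial $P$ on either side form a principal homogeneous space under $H^1(L,T)$, if there are any. The norm maps the first sequence to the second, and is the $\ell$-th power on $T$. Since $H^1(L,T)$ is killed by $2$ and $\ell$ is odd, the norm is bijective on these orbits provided $Y(R)$ has a point with polynomial $P$.

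Such a point exists exactly when $\gamma$ is a norm from $L\otimes K$ to $L$. This is equivalent to $\gamma$ being a norm from $L\otimes M$ to $L\otimes k$, since the latter condition makes both $\gamma^2$ and $\gamma^\ell$ norms from $L\otimes K$. The second assertion now follows from the Hasse norm theorem for cyclic extensions.
\end{proof}

\subsection{Orbital integrals}
For regular $z=(x_1,x_2)\in Z(F_v)$ and $\phi_i\in C_c^\infty(X(F_v))$ put
\[
O_z(\phi_1,\phi_2)=\int_{T(F_v)\backslash G(F_v)}\phi_1(x_1\cdot g)\,\overline{\phi_2(x_2\cdot g)}\,dg.
\]
Define $O_y(\tphi_1,\tphi_2)$ similarly for $\tphi_i\in C_c^\infty(X_i(F_v))$, using the same measure on $T(F_v)$. At finite places we give the maximal compact subgroups of $G(F_v)$ and $\tG(F_v)$ volume $1$. At infinite places we use the product measure on $\tG(F_v)\cong G(F_v)^\ell$. We say that $(\tphi_1,\tphi_2)$ \emph{matches} $(\phi_1,\phi_2)$ if $O_z=O_y$ whenever $z$ is the norm of $y$, and $O_z=0$ whenever $z$ is regular and not a norm.

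Suppose $|D_v|\le2$. Choose a place $w(v)$ of $K$ above $v$ with completion $F_v$. It gives a $k_v$-algebra map $p_1:M_v\to k_v$ with $p_1s_1=tp_1$. Put $p_{2i}=p_1\sigma^i$ and $p_{2i+1}=p_1\sigma^{-i}$. Then $(p_1,\dots,p_\ell)$ identifies $M_v$ with $k_v^\ell$. We have $p_\ell s_2=tp_\ell$, and for $1\le j<\ell$,
\[
p_{j+1}s_1=tp_j\quad(j\text{ even}),\qquad p_{j+1}s_2=tp_j\quad(j\text{ odd}).
\]
We may therefore use the following coordinates on $Y(F_v)$. Put $x_1=p_1(y_1)$ and $x_2=p_\ell(y_2)$, which lie in $X(F_v)$. For $1\le j<\ell$ let $c_j\in G(F_v)$ be $p_{j+1}(y_1)$ if $j$ is even and $p_{j+1}(y_2)$ if $j$ is odd. The action of $(g_1,\dots,g_\ell)\in\tG(F_v)$ is
\begin{equation}\label{eqn:chain}
x_1\mapsto x_1\cdot g_1,\qquad c_j\mapsto g_j^*c_jg_{j+1},\qquad x_2\mapsto x_2\cdot g_\ell.
\end{equation}
Given $\phi_1,\phi_2\in C_c^\infty(X(F_v))$ and real-valued $f_1,\dots,f_{\ell-1}\in C_c^\infty(G(F_v))$, set
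\begin{equation}\label{eqn:test}
\tphi_1=\phi_1(x_1)\prod_{j\text{ even}}f_j(c_j),\qquad\tphi_2=\phi_2(x_2)\prod_{j\text{ odd}}f_j(c_j).
\end{equation}
Writing $c^\dagger=(c^*)^{-1}$, set also
\[
\phi_2^f(x)=\int\phi_2\bigl(x\cdot c_1^\dagger c_2c_3^\dagger\cdots c_{\ell-1}\bigr)\prod_jf_j(c_j)\,dc_j.
\]

\begin{lem}\label{lem:small}
If $|D_v|\le2$, then $(\tphi_1,\tphi_2)$ matches $(\phi_1,\phi_2^f)$.
\end{lem}
\begin{proof}
The orbit $(a_1,a_2)$ is the norm of the orbit given by $b_1=(a_1,1,\dots,1)$ and $b_2=(1,\dots,1,a_2)$. Fix a basis of $L$ over $F_v$. Use it in the odd coordinates of $k_v^\ell$, and use its dual for the trace form in the even coordinates. In these bases $y$ has all $c_j=1$, and its coordinates $(x_1,x_2)$ represent the orbit $(a_1,a_2)$. In the integral $O_y$ substitute $c_j=g_j^*g_{j+1}$. Then $g_\ell=g_1c_1^\dagger c_2\cdots c_{\ell-1}$, and the lemma follows.
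\end{proof}

Let $b$ denote the base change homomorphism from the spherical Hecke algebra of $\tG(F_v)$ to that of $G(F_v)$. We write $\one$ also for the characteristic function of $X_i(\cO_v)$.

\begin{lem}\label{lem:hecke}
Let $v$ be a finite place unramified in $M$. Then $(R(h)\one,\one)$ matches $(R(bh)\one,\one)$ for every spherical $h$ on $\tG(F_v)$.
\end{lem}
\begin{proof}
We may suppose that $h$ is a product of real-valued factors, one for each place of $M$ above $v$. On $X_i(F_v)$ we have $R(h'\circ s_i)\one=R(h')\one$ for each such factor $h'$. This is trivial if $s_i$ fixes the place, and otherwise follows from the invariance of spherical functions under transposition. Moreover, Hecke operators commute, and can be moved from one argument of $O_y$ to the other by adjunction. So $O_y(R(h)\one,\one)$ is unchanged when any factor of $h$ is replaced by a conjugate under $D$. The same is true of $O_z(R(bh)\one,\one)$. We may therefore suppose that $h$ is concentrated at a single place $W$ of our choice.

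If $|D_v|\le2$, take $W$ in the coordinate $p_1$. Then $bh=h$, and Lemma~\ref{lem:small} applies with each $f_j$ equal to the unit of the Hecke algebra.

Otherwise $D_v=\langle\sigma\rangle$, and both reflections interchange the two places $W$, $W'$ above $v$. Identify $X_i(F_v)$ with $\GL_n(M_W)$. A pair $(g,g')\in\GL_n(M_W)\times\GL_n(M_{W'})$ acts by $y_i\mapsto s_i(g')^{\mathrm T}y_ig$, and $(R(h)\one)(y_1)=h(y_1^{-1})$. Integrating over $g'$ gives
\[
O_y=\int_{L^\times\backslash\GL_n(M_W)}h\bigl(g^{-1}\delta\,\sigma(g)\bigr)\,dg,\qquad\delta=y_1^{-1}\sigma(y_2).
\]
In a basis of $L$ over $F_v$ we have $\delta=b_1^{-1}\sigma(b_2)$, whose norm is $\gamma$. In the same way $O_z$ is the ordinary orbital integral of $bh$ at $\gamma\in\GL_n(F_v)$. The fundamental lemma for cyclic base change \cite[Chapter 1, Theorem 4.5]{AC} says that these two integrals are equal, and that the second vanishes if $\gamma$ is not a norm.
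\end{proof}

\section{Proof of Theorem~\ref{thm:bc}}\label{sec:bc}

The representation $\tau_M$ has a supercuspidal component, so $\tau$ is primitive. We must show that one candidate is valid at all the places with $|D_v|=2$, since the other places split in $k$. After a twist we may suppose that $\tau$ is trivial on $\R_{>0}$.

We may also suppose that $M$ and $\tau$ are unramified wherever $|D_v|=\ell$. Indeed, by the Grunwald--Wang theorem there is a cyclic extension $F'/F$ of degree $\ell$ that has the same completions as $M$ at the offending places. It can be chosen so that any given finite set of places with $|D_v|\le2$, including $v_0$ and $v_1$, splits completely. It is disjoint from $M$, since $D$ has no quotient of order $\ell$. Our supposition holds over $F'$, and Lemma~\ref{lem:aux} completes the reduction.

\subsection{The test functions}
Write $\alpha_v=\alpha(\tau_v)$. Let $S$ be a finite set of places with $|D_v|\le2$ that contains:
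\begin{itemize}
\item $v_0$, $v_1$, the infinite places, and the places where $M$ or $\tau$ ramifies;
\item the finitely many other places where $\alpha_v\one=0$, none of which splits in $k$;
\item three places where $\tau_v\not\cong\tau_v\otimes\eta_v$. There are infinitely many of these, as $\tau\not\cong\tau\otimes\eta$.
\end{itemize}
Let $\Sigma\subset S$ consist of the places with $|D_v|=2$. At each $v\in S$ we choose $\phi_1$, $\phi_2$ and $f_j$ as in \eqref{eqn:test}. At the places of $\Sigma$ these are arbitrary. At the other places of $S$ we fix them so that
\begin{equation}\label{eqn:nonzero}
\langle\alpha_v\phi_1,\alpha_v\phi_2^f\rangle\ne0,
\end{equation}
which is possible by taking $\phi_1=\phi_2$ and the $f_j$ close to the delta function. At $v_0$ and $v_1$, where $X(F_v)\cong\GL_n(F_v)$, we make the following particular choices.

At $v_0$ let $\phi_1=\phi_2$ be a non-zero diagonal matrix coefficient of $\tau_{v_0}$, multiplied by the characteristic function of $|\det|=1$.

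At $v_1$, the orthogonality relations provide an elliptic regular element $\gamma_0$ at which the character $\Theta$ of $\tau_{v_1}$ is non-zero. Let $J$ be a principal congruence subgroup such that $J\gamma_0J$ consists of elliptic regular elements and $\Theta$ is constant on it. Let $\phi_1$ and $\phi_2$ be the characteristic functions of $J$ and $J\gamma_0J$. Then $\langle\alpha_{v_1}\phi_1,\alpha_{v_1}\phi_2\rangle$ is a non-zero multiple of $\Theta(\gamma_0)$.

At both places let every $f_j$ be the normalized characteristic function of a principal congruence subgroup of $G(F_v)$ that fixes $\phi_2$. Then $\phi_2^f=\phi_2$, and \eqref{eqn:nonzero} holds.

Outside $S$ we use $\one$. We denote the resulting adelic functions again by $\tphi_1$, $\tphi_2$, $\phi_1$, $\phi_2^f$. At $v_0$ each of them generates, under a suitable factor $\GL_n(F_{v_0})$, a representation whose proper Jacquet modules vanish. So the four theta series, formed for $M/K_1$, $M/K_2$ and $k/F$ as appropriate, are cuspidal. They are therefore rapidly decreasing \cite[Section I.2]{MW}, and in particular square-integrable.

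\subsection{The geometric comparison}
\begin{lem}\label{lem:rtf}
For every $h$ in the spherical Hecke algebra of $\tG(\A^S)$,
\[
\bigl\langle R(h)\theta_{\tphi_1},\theta_{\tphi_2}\bigr\rangle=\bigl\langle R(bh)\theta_{\phi_1},\theta_{\phi_2^f}\bigr\rangle,
\]
where the inner products are those of $L^2(\tG(F)\backslash\tG(\A))$ and $L^2(G(F)\backslash G(\A))$.
\end{lem}
\begin{proof}
By the choice at $v_1$, every rational point in the support of the test functions, on either side, has $P$ irreducible over $F_{v_1}$. So it is regular and $L$ is a field. As $v_1$ splits in $k$, the field $L$ does not contain $k$. Hence $T$ is anisotropic, and $T(F)\backslash T(\A)$ has finite volume $\nu(T)$. Unfolding turns the two sides into
\[
\sum_y\nu(T)\prod_vO_y\qquad\text{and}\qquad\sum_z\nu(T)\prod_vO_z,
\]
summed over the rational orbits of this kind. By Lemmas~\ref{lem:orbits}--\ref{lem:hecke}, the term of $y$ equals the term of its norm, and the remaining terms on the right vanish.

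It remains to justify the unfolding. Replace the test functions by non-negative majorants of the same shape, leaving them unchanged at $v_1$. By the equality of terms just proved, it is enough to show that the second sum has finitely many non-zero terms, each finite. The coefficients of $P$ lie in $F$ and in a compact subset of $\A$, so only finitely many $P$ occur. Fix one. For all $v$ outside a finite set depending on $P$, a point of $Z(\cO_v)$ with polynomial $P$ corresponds to a fractional ideal of $L\otimes k_v$ that is self-dual for the first form. Such an ideal exists only if $a_1$ is a local norm. By the Hasse norm theorem this leaves finitely many orbits. Moreover $T(F_v)$ permutes these ideals transitively, so $O_z=1$ for almost all $v$.
\end{proof}

\subsection{The spectral comparison}
\begin{lem}\label{lem:spectral}
There is a constant $c>0$, independent of the test functions, such that
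\[
\bigl\langle\theta^{\tau_M}_{\tphi_1},\theta^{\tau_M}_{\tphi_2}\bigr\rangle=c\,\bigl\langle\theta^{\tau_k}_{\phi_1},\theta^{\tau_k}_{\phi_2^f}\bigr\rangle.
\]
\end{lem}
\begin{proof}
The cuspidal part of each $L^2$-space is $\bigoplus_\Pi\int^\oplus_\R\Pi\otimes|\det|^{iu}\,du$, where $\Pi$ runs over the cuspidal representations trivial on $\R_{>0}$. Let $\Omega$ be the compact space of families of Satake parameters at the places $W$ of $M$ outside $S$, whose entries have absolute value in $[q_W^{-1/2},q_W^{1/2}]$ and are permuted by $z\mapsto1/\bar z$. By Parseval's formula, each side of Lemma~\ref{lem:rtf} is the integral of the Satake transform of $h$ against a finite complex measure on $\Omega$. By the Stone--Weierstrass theorem the two measures are equal.

Restrict them to the injective curve $u\mapsto\tau_M\otimes|\det|^{iu}$. By strong multiplicity one, only $\Pi=\tau_M$ contributes on the left, and only the $\Pi=\tau_k\otimes\omega^j$ can contribute on the right. These $\ell$ twists are distinct because $\tau_M$ is cuspidal. Since $\omega^t=\omega^{-1}$, the only $t$-invariant one is $\tau_k$, so the others do not occur in $\theta_{\phi_1}$. The densities of the two restricted measures with respect to $du$ are continuous, because $\log|\det|$ is bounded on the supports of the theta series. They therefore agree at $u=0$.
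\end{proof}

\subsection{The signs}
Let $\tau'$ be a candidate for $\tau$. We apply Theorem~\ref{thm:FLO} to $\tau$, and also to $\tau'$ and $M/K$ with the additive character $\psi\circ\Tr_{K/F}$. For $v\in\Sigma$, the local extension and additive character at $w(v)$ are $k_v/F_v$ and $\psi_v$. So $\alpha_v$ and $\alpha'_v=\alpha(\tau'_{w(v)})$ are equivariant maps with the same source and target. On $\bigotimes_{v\in\Sigma}C_c^\infty(X(F_v))$ define
\[
\beta\Bigl(\bigotimes\phi_v\Bigr)=\bigotimes\alpha_v\phi_v+\bigotimes\alpha_v\phi_v^\eta,
\]
and define $\beta'$ in the same way using the $\alpha'_v$.

By \eqref{eqn:nonzero}, the right-hand side of Lemma~\ref{lem:spectral} is a fixed non-zero multiple of $\langle\beta\phi_{1,\Sigma},\beta\phi^f_{2,\Sigma}\rangle$. The only places of $K$ above $S$ that do not split in $M$ are the $w(v)$ with $v\in\Sigma$. Hence $\theta^{\tau_M}_{\tphi_1}$ is the tensor product of $\beta'\phi_{1,\Sigma}$ with a vector that does not depend on $\phi_{1,\Sigma}$. These statements extend by linearity from pure tensors to all $\phi_{1,\Sigma}$ and $\phi_{2,\Sigma}$. Let the $f_j$ at $\Sigma$ tend to delta functions. We find that $\beta'\phi=0$ implies $\langle\beta\phi,\beta\phi\rangle=0$. Both maps are equivariant, with the same irreducible target. So Schur's lemma (applied to Harish-Chandra modules at the infinite places) gives $\beta=\lambda\beta'$ for a scalar $\lambda$.

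For a sign $e$, let $\alpha_v^e$ be the restriction of $\alpha_v$ to the functions supported where $\eta_v(\det x)=e$, and likewise for $\alpha'_v$. We have shown that
\begin{equation}\label{eqn:signs}
\bigotimes_{v\in\Sigma}\alpha_v^{e_v}=\lambda\bigotimes_{v\in\Sigma}{\alpha'_v}^{e_v}\qquad\text{whenever }\prod_{v\in\Sigma}e_v=1.
\end{equation}
Let $\Sigma_0$ be the set of $v\in\Sigma$ for which $\alpha_v^+$ and $\alpha_v^-$ are both non-zero. By parts (ii) and (iii) of Theorem~\ref{thm:FLO}, it contains the three places chosen with $\tau_v\not\cong\tau_v\otimes\eta_v$.

Any sign at one place $v$ can thus be completed to a system of signs with product $1$, such that the other factors on the left of \eqref{eqn:signs} are non-zero. Applying this when $\alpha_v^e\ne0$ shows that $\lambda\neq0$ and ${\alpha'_v}^e=c_v^e\alpha_v^e$ with $c_v^e\ne0$. Applying it when $\alpha_v^e=0$ then shows that ${\alpha'_v}^e=0$.

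Put $r_v=c_v^+/c_v^-$ for $v\in\Sigma_0$. Given distinct $v,v'\in\Sigma_0$, we may choose $e_v$ and $e_{v'}$ freely, using a third place of $\Sigma_0$ to correct the product. Reversing both of these signs in \eqref{eqn:signs} gives $r_vr_{v'}=1$ and $r_v=r_{v'}$. So the $r_v$ are all $1$ or all $-1$.

In the first case $\alpha'_v$ is proportional to $\alpha(\tau_v)$ for every $v\in\Sigma$. In the second it is proportional to $\alpha(\tau_v\otimes\eta_v)$ for every $v\in\Sigma$. By Theorem~\ref{thm:FLO}(iii), one of the candidates $\tau'$, $\tau'\otimes\eta_K$ has component $\tau_v$ at $w(v)$ for all $v\in\Sigma$. The other places of $K$ above such $v$ split in $M$, so the components there are determined by $\tau_M$ and are correct. This candidate is therefore valid at every place of $S$. As $S$ can be taken arbitrarily large and there are only two candidates, one of them is valid everywhere. This completes the proof. \qed

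\begin{thebibliography}{99}

\bibitem{AG} A.~Aizenbud and D.~Gourevitch, \emph{Smooth transfer of Kloosterman integrals (the Archimedean case)}, Amer. J. Math. \textbf{135} (2013).

\bibitem{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies \textbf{120}, Princeton, 1989.

\bibitem{BZ} I.~N.~Bernstein and A.~V.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977).

\bibitem{Box} J.~Box, \emph{Elliptic curves over totally real quartic fields not containing $\sqrt5$ are modular}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem{BCDT} C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{CN} A.~Caraiani and J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

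\bibitem{CPS} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES \textbf{79} (1994).

\bibitem{CPS2} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, \emph{Remarks on Rankin--Selberg convolutions}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem{DNS} M.~Derickx, F.~Najman and S.~Siksek, \emph{Elliptic curves over totally real cubic fields are modular}, Algebra Number Theory \textbf{14} (2020).

\bibitem{FLO} B.~Feigon, E.~Lapid and O.~Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem{FLS} N.~Freitas, B.~V.~Le Hung and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015).

\bibitem{Getz} J.~R.~Getz, \emph{An approach to nonsolvable base change and descent}, J. Ramanujan Math. Soc. \textbf{27} (2012).

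\bibitem{GW} J.~R.~Getz and E.~Wambach, \emph{Twisted relative trace formulae with a view towards unitary groups}, Amer. J. Math. \textbf{136} (2014).

\bibitem{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{Generic automorphic forms on $\SO(2n+1)$: functorial lift to $\GL(2n)$, endoscopy, and base change}, Int. Math. Res. Not. (2001), no.~14.

\bibitem{Gross} B.~H.~Gross, \emph{On the Langlands correspondence for symplectic motives}, Izv. Math. \textbf{80} (2016).

\bibitem{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies \textbf{151}, Princeton, 2001.

\bibitem{Henniart} G.~Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France \textbf{140} (2012).

\bibitem{Jacquet1} H.~Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. \textbf{120} (2003).

\bibitem{Jacquet2} H.~Jacquet, \emph{Kloosterman identities over a quadratic extension II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

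\bibitem{JPSS1} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, \emph{Automorphic forms on $\GL(3)$ II}, Ann. of Math. \textbf{109} (1979).

\bibitem{JPSS2} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).

\bibitem{MR} Z.~Mao and S.~Rallis, \emph{Cubic base change for $\GL(2)$}, Canad. J. Math. \textbf{52} (2000).

\bibitem{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{OpenAI} OpenAI, \emph{Modularity of elliptic curves over imaginary quadratic fields}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Ram} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000).

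\bibitem{Shahidi} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981).

\bibitem{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995).

\bibitem{Wang} J.~Wang, \emph{Strong Artin conjecture for generalized octahedral representations in $\GL_3$}, arXiv:2609.38231.

\bibitem{Wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. \textbf{141} (1995).

\end{thebibliography}

\end{document}
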